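# Loop equations for Gaussian multiplicative chaos, and the quantum spectral curve of the boundary sinh-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we compute the partition function of the boundary sinh-Gordon model on the disc, defined by its path integral, for every coupling $0<b\le 1$. It is the Wronskian of the two decreasing solutions of the generalized Mathieu equation, as conjectured in the physics literature. Equivalently, we find the joint law of the total masses of the two chaos measures $e^{bX}$ and $e^{-bX}$ on the circle, of which the Fyodorov–Bouchaud formula gives the marginals. The proof treats a power of the chaos as a $\beta$-ensemble with negative $\beta$ and a negative number of eigenvalues, and solves its loop equations. We deduce the exact free energy, the location of the Lee–Yang zeros, and sharp small deviation asymptotics.

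## 1 Introduction

### Exact formulas for multiplicative chaos

Let $X$ be the log-correlated Gaussian field on the unit circle. For $0<b<1$, let $M_+$ and $M_-$ be the total masses of the Gaussian multiplicative chaos measures $:e^{\pm bX}:d\theta/2\pi$. The law of each of them is given by

$$\mathbb E\,[M_\pm^{-s}]=\Gamma(1+b^2s)\,\Gamma(1-b^2)^{s},\qquad \operatorname{Re}s>-1/b^2. \tag{1.1}$$

This formula was predicted by Fyodorov and Bouchaud [1] and proved by Remy [2]. A second proof is due to Chhaibi and Najnudel [3]. Like the DOZZ formula [4] and its boundary counterparts [5], it involves a single exponential of the field, and belongs to Liouville conformal field theory.

When both exponentials are present, conformal invariance is lost and one obtains the sinh-Gordon models. They are expected to be integrable. However, the results proved from the path integral are constructions and estimates, for instance [6, 7] for the model with a bulk interaction.

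### The conjecture

We consider the model whose interaction sits on the boundary of the disc. Its partition function with momentum $P$ is

$$Z(\mu,P)=\int_{\mathbb R}dc\;e^{2iPc}\;\mathbb E\Big[\exp\big(-\mu\,e^{bc}M_+-\mu\,e^{-bc}M_-\big)\Big]. \tag{1.2}$$

For imaginary $b$, the analogous quantity is a convergent series of Coulomb gas integrals. Fendley, Lesage and Saleur [8] expanded these integrals in Jack polynomials. Dorey and Tateo [9] and Bazhanov, Lukyanov and Zamolodchikov [10] then identified the series with the spectral determinant of an anharmonic oscillator. This is the ODE/IM correspondence. The mathematical works [11, 12] also concern imaginary coupling.

For real $b$, Al. Zamolodchikov [13] proposed to replace the oscillator by the generalized Mathieu equation

$$-\psi''+\kappa^2\big(e^{x/b}+e^{-bx}\big)\psi=P^2\psi. \tag{1.3}$$

See also Fateev and Lukyanov [14], where Wronskians of this kind are proposed as exact boundary amplitudes. In our normalization, the conjecture says that $Z$ is the Wronskian $W$ of the two decreasing solutions of (1.3):

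$$Z(\mu,P)=W(\kappa,P),\qquad (b\kappa)^{1+b^2}=\frac{b^2\mu}{\Gamma(1-b^2)}. \tag{1.4}$$

The arguments available for imaginary $b$ do not apply here. The variables $M_\pm$ have only finitely many positive integer moments, so (1.2) cannot be expanded in Coulomb gas integrals. To our knowledge, (1.4) was open for every real $b$.

We prove (1.4) for all $0<b<1$, and at the critical point $b=1$.

### Link with $\beta$ matrix models

Our method comes from the treatment of $\beta$-ensembles in Marchal's thesis [15] and in [16]. There, loop equations are solved for arbitrary $\beta$ without reference to a convergent integral, and the spectral curve becomes a Schrödinger equation. The thesis also converts chains of matrices with a Cauchy interaction into sums over partitions.

We show that $M_\pm^{-s}$ satisfies the loop equations of a circular ensemble with

$$\beta=-b^2,\qquad N=-s,$$

where the Vandermonde determinant has exponent $2\beta$. The solution of these equations is rational in $(\beta,N)$, so it can be read from ordinary ensembles. Such a continuation in $\beta$ and $N$ is the replica method of [1, 17], and here the loop equations justify it. Parseval's identity then replaces the expansion in $\mu$. It produces a convergent sum over partitions, which turns out to be the Mellin transform of $W$.

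### Outline of the article

- Section 2 defines the model and the Wronskian.
- Section 3 derives the loop equations and shows that their solution is unique.
- Section 4 computes the joint moments of $M_+$ and $M_-$ (Theorem 4.2).
- Section 5 proves the conjecture (Theorem 5.3).
- Section 6 contains the applications and the case $b=1$.
- Section 7 is the conclusion. Two technical proofs are given in the appendices.

## 2 The model and its quantum spectral curve

Throughout the article we write

$$\tau=b^2,\qquad Q=b+1/b.$$

### 2.1 Multiplicative chaos on the circle

Let $\xi_1,\xi_2,\dots$ be independent standard complex Gaussian variables, and set

$$X(\theta)=\sum_{k\ge1}\frac{\xi_ke^{ik\theta}+\bar\xi_ke^{-ik\theta}}{\sqrt k}.$$

The covariance of $X$ is $C(\theta-\theta')$, with $C(\theta)=-2\ln|2\sin(\theta/2)|$. Let $X_\varepsilon$ be the convolution of $X$ with a smooth, even, compactly supported probability density at scale $\varepsilon$. Let $C_\varepsilon$ be its covariance.

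Besides (1.1), we use the following standard facts [18, 19, 20], valid for $0<b<1$.

1. The measures $\exp\big(\pm bX_\varepsilon-\frac{b^2}2C_\varepsilon(0)\big)\frac{d\theta}{2\pi}$ converge weakly, in probability, to nonzero measures $M_\pm(d\theta)$ without atoms.
2. Each negative moment of their total masses is bounded uniformly in $\varepsilon$.
3. Adding a trigonometric polynomial $f$ to $X$ multiplies $M_\pm(d\theta)$ by $e^{\pm bf}$.

It is convenient to normalize the masses and the coupling by

$$L_\pm=\Gamma(1-\tau)M_\pm,\qquad \hat\mu=\mu/\Gamma(1-\tau).$$

Then $\mathbb E[L_\pm^{-s}]=\Gamma(1+\tau s)$.

### 2.2 The partition function

The field $\varphi=c+X$, with $c$ distributed according to Lebesgue measure, is the boundary value of the Neumann free field on the disc. Hence (1.2) is the path integral with action

$$\frac1{4\pi}\int|\nabla\varphi|^2+\frac{\mu}{\pi}\oint\cosh(b\varphi)\,d\theta$$

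and with an insertion $e^{2iP\varphi(0)}$ at the center.

All negative moments of $M_\pm$ are finite. Therefore the expectation in (1.2) decreases faster than any exponential of $|c|$, and $Z$ is an entire function of $P$. It is even because $X$ and $-X$ have the same law.

### 2.3 The decreasing solutions

**Definition 2.1.** For $b,\kappa>0$, let $\psi_\pm$ be the solutions of (1.3) such that

$$\psi_+\underset{x\to+\infty}{\sim}\sqrt{\frac\pi\kappa}\,\exp\Big(-\frac{x}{4b}-2b\kappa\,e^{x/2b}\Big),\qquad \psi_-\underset{x\to-\infty}{\sim}\sqrt{\frac\pi\kappa}\,\exp\Big(\frac{bx}{4}-\frac{2\kappa}b\,e^{-bx/2}\Big).$$

We write $[f,g]=fg'-f'g$ and define $W(\kappa,P)=[\psi_+,\psi_-]$.

Their existence follows from the Liouville–Green theorem [21, Ch. 6], which we use in the following form. Consider $\psi''=(V+q)\psi$ with $V>0$, on an interval where

$$\mathcal V=\int\Big(\big|V^{-1/4}(V^{-1/4})''\big|+|q|\,V^{-1/2}\Big)dx<\infty.$$

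Then there are solutions $V^{-1/4}e^{\pm\int\sqrt V}(1+\epsilon_\pm)$, with $|\epsilon_\pm|$ and $\frac12V^{-1/2}|\epsilon_\pm'|$ at most $e^{\mathcal V/2}-1$. Each error vanishes at the end where the corresponding solution is recessive, and has a finite limit at the other end.

These solutions are built by a Volterra iteration which converges locally uniformly in the parameters. Thus $W$ is entire in $P^2$ and continuous in $(b,\kappa)$.

## 3 Loop equations

Let $h(\theta)=\sum_{j\ne0}t_je^{ij\theta}$ be a real trigonometric polynomial, so that $t_{-j}=\bar t_j$. We write $\partial_j=\partial/\partial t_j$ for the Wirtinger derivatives.

**Definition 3.1.** A function $\Phi(t)$ satisfies the loop equations with parameters $(\beta,N)$ if it is invariant under rotations of $h$ and if, for all $k\ge1$,

$$\Big[\big(\beta N+(1-\beta)k\big)\partial_k+\beta\sum_{l=1}^{k-1}\partial_l\partial_{k-l}+\sum_{j\neq0}j\,t_j\,\partial_{j+k}\Big]\Phi=0. \tag{3.1}$$

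Here $\partial_0$ means multiplication by $N$. When $\Phi(0)\ne0$, the correlators of $\Phi$ are indexed by two partitions $\rho,\eta$:

$$C_{\rho,\eta}=\frac1{\Phi(0)}\Big(\prod_i\partial_{\rho_i}\prod_i\partial_{-\eta_i}\Phi\Big)(0).$$

### 3.1 The circular ensemble

For $\beta>0$ and a positive integer $N$, consider

$$\Phi(t)=\int\prod_{i<j}|z_i-z_j|^{2\beta}\prod_{i=1}^Ne^{h(\theta_i)}d\theta_i,\qquad z_i=e^{i\theta_i}.$$

Multiply the integrand by $z_i^k$, differentiate in $\theta_i$, sum over $i$ and integrate. The result vanishes. This gives (3.1), thanks to the identity

$$\sum_{i<j}(z_i^k-z_j^k)\frac{z_i+z_j}{z_i-z_j}=(N-k)\,p_k+\sum_{l=1}^{k-1}p_l\,p_{k-l},\qquad p_k=\sum_iz_i^k.$$

The correlators are the ensemble averages $C_{\rho,\eta}=\langle p_\rho(z)\,p_\eta(\bar z)\rangle_N$.

### 3.2 The chaos

**Theorem 3.2.** For $0<b<1$ and $s>0$, the function

$$\Phi_s(t)=\mathbb E\Big[\Big(\int e^{h(\theta)}M_+(d\theta)\Big)^{-s}\Big]$$

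satisfies the loop equations with $\beta=-b^2$ and $N=-s$.

*Proof.* See Appendix A. ∎

### 3.3 Uniqueness of the solution

**Lemma 3.3.** There are rational functions $R_{\rho,\eta}(\beta,N)$ with the following property. Fix $\beta\ne0$ and $m\ge0$. For all $N$ outside a finite set, and all $|\rho|,|\eta|\le m$, the function $R_{\rho,\eta}$ is regular at $(\beta,N)$, and every solution of the loop equations has $C_{\rho,\eta}=R_{\rho,\eta}(\beta,N)$.

*Proof.* Rotation invariance gives $C_{\rho,\eta}=0$ unless $|\rho|=|\eta|$. Also $C_{\emptyset,\emptyset}=1$. We proceed by induction on the level $m=|\rho|=|\eta|$.

Fix $\eta$. For each partition $\rho$ of $m$, take (3.1) with $k=\rho_1$. Apply $\prod_{i\ge2}\partial_{\rho_i}\prod_i\partial_{-\eta_i}$ and set $t=0$. Three kinds of terms appear.

- The term $\beta N\partial_k$ gives $\beta N\,C_{\rho,\eta}$.
- The terms $jt_j\partial_{j+k}$ with $j<0$ give correlators of level $m-\min(k,|j|)<m$, with coefficients polynomial in $N$.
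- All other terms give correlators $C_{\tilde\rho,\eta}$ with $|\tilde\rho|=m$, with coefficients polynomial in $\beta$ and independent of $N$.

The vector $(C_{\rho,\eta})_{|\rho|=m}$ therefore solves a square linear system with matrix $\beta N\,\mathrm{Id}+A_m(\beta)$. The right-hand side is known by induction. For $\beta\ne0$ the determinant is a nonzero polynomial in $N$, and Cramer's rule concludes. ∎

## 4 The sum over partitions

We denote by $(i,j)$ the box in row $i$ and column $j$ of a partition $\lambda$, and define

$$k_\lambda(u)=\prod_{(i,j)\in\lambda}\frac{u+(i-1)\tau+j-1}{u+i\tau+j},\qquad \mathcal S(u_+,u_-)=\sum_\lambda k_\lambda(u_+)\,k_\lambda(u_-). \tag{4.1}$$

The sum runs over all partitions, including the empty one. Its terms are positive when $\tau,u_\pm>0$.

### 4.1 Two ensembles with a Cauchy interaction

Let $\ell(\rho)$ be the number of parts of $\rho$. Let $\mathsf z_\rho=\prod_kk^{m_k}m_k!$, where $m_k$ is the multiplicity of $k$ in $\rho$. The next lemma is the computation of [8], stated so that it can be continued in $\beta$ and $N$.

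**Lemma 4.1.** Put $\tau=-\beta$ in (4.1). For every $m\ge0$, the following is an identity of rational functions of $(\beta,N,N')$:

$$\sum_{|\rho|=|\eta|=m}\frac{\beta^{\ell(\rho)+\ell(\eta)}}{\mathsf z_\rho\,\mathsf z_\eta}\,R_{\rho,\eta}(\beta,N)\,R_{\eta,\rho}(\beta,N')=\sum_{|\lambda|=m}k_\lambda(\beta N)\,k_\lambda(\beta N'). \tag{4.2}$$

*Proof.* It is enough to prove (4.2) for every $\beta>0$ and all sufficiently large integers $N,N'$.

Let $\mathsf P_\lambda,\mathsf Q_\lambda$ be the dual bases of Jack polynomials with parameter $1/\beta$. We use two formulas from [22, Ch. VI, §10]. The first is the Cauchy identity

$$\Pi_m(z,w):=\sum_{|\rho|=m}\frac{\beta^{\ell(\rho)}}{\mathsf z_\rho}\,p_\rho(z)p_\rho(w)=\sum_{|\lambda|=m}\mathsf P_\lambda(z)\mathsf Q_\lambda(w).$$

The second is the orthogonality relation in the circular ensemble:

$$\big\langle \mathsf P_\lambda(z)\,\mathsf Q_{\nu}(\bar z)\big\rangle_N=\delta_{\lambda\nu}\prod_{(i,j)\in\lambda}\frac{\beta(N-i+1)+j-1}{\beta(N-i)+j}=\delta_{\lambda\nu}\,k_\lambda(\beta N).$$

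Let $z$ and $w$ be independent circular ensembles of sizes $N$ and $N'$. By Section 3.1 and Lemma 3.3, the left-hand side of (4.2) is the average of $\Pi_m(z,\bar w)\,\Pi_m(w,\bar z)$. This average equals

$$\sum_{|\lambda|=|\nu|=m}\big\langle \mathsf P_\lambda(z)\mathsf Q_\nu(\bar z)\big\rangle_N\,\big\langle \mathsf P_\nu(w)\mathsf Q_\lambda(\bar w)\big\rangle_{N'},$$

which is the right-hand side. ∎

### 4.2 The joint moments

**Theorem 4.2.** Let $0<b<1$ and $\operatorname{Re}s_\pm>-1/b^2$. Then

$$\boxed{\ \mathbb E\big[L_+^{-s_+}L_-^{-s_-}\big]=\Gamma(1+b^2s_+)\,\Gamma(1+b^2s_-)\;\mathcal S(b^2s_+,b^2s_-)\ } \tag{4.3}$$

and both sides converge absolutely.

For imaginary $s_\pm$, this is the characteristic function of $(\ln L_+,\ln L_-)$. It therefore determines the joint law.

*Proof.* We treat real $s_\pm>0$ here. The extension to the whole range is in Appendix B.

Let $f=\sum_k k^{-1/2}(f_ke^{ik\theta}+\bar f_ke^{-ik\theta})$ be a trigonometric polynomial. The density of the law of $X+f$ with respect to that of $X$ is

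$$\exp\sum_k\big(f_k\bar\xi_k+\bar f_k\xi_k-|f_k|^2\big)=\sum_{\alpha,\gamma}\frac{f^\alpha\bar f^\gamma}{\alpha!\,\gamma!}\,H_{\alpha,\gamma}.$$

Here $\alpha,\gamma$ are multi-indices and the $H_{\alpha,\gamma}$ are the complex Hermite polynomials. They form an orthogonal basis of $L^2$, with $\overline{H_{\alpha,\gamma}}=H_{\gamma,\alpha}$ and squared norm $\alpha!\,\gamma!$. Hence, for $F,G\in L^2$,

$$\mathbb E[FG]=\sum_{\alpha,\gamma}\frac{\mathbb E[FH_{\alpha,\gamma}]\;\mathbb E[GH_{\gamma,\alpha}]}{\alpha!\,\gamma!}, \tag{4.4}$$

with absolute convergence. Moreover, $\mathbb E[FH_{\alpha,\gamma}]$ is the derivative $\partial_f^\alpha\partial_{\bar f}^\gamma$ of $\mathbb E[F(X+f)]$ at $f=0$.

Take $F=M_+^{-s_+}$ and $G=M_-^{-s_-}$, which belong to $L^2$. By fact 3 of Section 2.1, $\mathbb E[F(X+f)]$ is $\Phi_{s_+}$ evaluated at $t_k=bf_k/\sqrt k$. In the same way, $\mathbb E[G(X+f)]$ is $\Phi_{s_-}$ evaluated at $t_k=-bf_k/\sqrt k$.

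Each pair of derivatives in (4.4) thus brings a factor $-b^2/k=\beta/k$. Reading $\alpha,\gamma$ as the multiplicities of two partitions $\rho,\eta$, we get

$$\frac{\mathbb E[M_+^{-s_+}M_-^{-s_-}]}{\mathbb E[M_+^{-s_+}]\,\mathbb E[M_-^{-s_-}]}=\sum_{m\ge0}\ \sum_{|\rho|=|\eta|=m}\frac{\beta^{\ell(\rho)+\ell(\eta)}}{\mathsf z_\rho\,\mathsf z_\eta}\,C_{\rho,\eta}(s_+)\,C_{\eta,\rho}(s_-),$$

where $C_{\rho,\eta}(s)$ are the correlators of $\Phi_s$.

Fix $m$. By Theorem 3.2 and Lemmas 3.3 and 4.1, the inner sum equals $\sum_{|\lambda|=m}k_\lambda(\tau s_+)k_\lambda(\tau s_-)$ whenever $s_\pm$ avoid a finite set. Both expressions are continuous in $s_\pm>0$, so they agree everywhere. Summing over $m$ and using (1.1) gives (4.3). ∎

**Remark 4.3.** For $s_-=-1$ only one-row partitions contribute, and Gauss's summation formula gives

$$\mathcal S(u,-\tau)=\frac{\Gamma(1+u+\tau)\,\Gamma(1+2\tau)}{\Gamma(1+u+2\tau)\,\Gamma(1+\tau)}.$$

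At $u=-\tau$ we recover $\mathbb E[M_+M_-]=\int|1-e^{i\theta}|^{2\tau}\frac{d\theta}{2\pi}=\Gamma(1+2\tau)/\Gamma(1+\tau)^2$.

**Remark 4.4.** Sums of the shape (4.1) also occur as $qq$-characters [23], and as eigenvalues of transfer matrices of quantum toroidal $\mathfrak{gl}_1$ [24].

## 5 From partitions to the Schrödinger equation

### 5.1 Change of variable

In Sections 5.1 to 5.3, $b$ is any positive number. Define $y$, $a$ and $\zeta$ by

$$e^y=b^2\kappa^2e^{x/b},\qquad a=ibP,\qquad \tau^2\zeta=(b\kappa)^{2+2\tau}.$$

The relation between $\kappa$ and $\mu$ in (1.4) is then $\zeta=\hat\mu^2$. Equation (1.3) becomes

$$\chi''=\big(a^2+e^y+\tau^2\zeta\,e^{-\tau y}\big)\chi. \tag{5.1}$$

Put $w=\zeta e^{-\tau y}$. In terms of modified Bessel functions, the solutions $\chi_\pm=b^{\mp1/2}\psi_\pm$ satisfy

$$\chi_+\underset{y\to+\infty}\sim2K_{2a}(2e^{y/2}),\qquad \chi_-\underset{y\to-\infty}\sim2K_{2a/\tau}(2\sqrt w).$$

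Their Wronskian in the variable $y$ is $bW$.

We now assume $a>0$, which makes all the terms below positive. We fix $\sigma>a/\tau$ and set

$$s_\pm=\sigma\pm a/\tau,\qquad u_\pm=\tau s_\pm.$$

### 5.2 Expansion of the decreasing solution

Let $\chi_0=2K_{2a}(2e^{y/2})$ and $J=I_{2a}(2e^{y/2})$. They solve (5.1) with $\zeta=0$, and $[\chi_0,J]=1$. For $n\ge1$ define

$$\chi_n(y)=\int_y^\infty\big(\chi_0(y)J(y')-J(y)\chi_0(y')\big)\,e^{-\tau y'}\chi_{n-1}(y')\,dy'.$$

Then

$$\chi_n''=(a^2+e^y)\chi_n+e^{-\tau y}\chi_{n-1}. \tag{5.2}$$

Since $J/\chi_0$ increases, the kernel in the integral lies between $0$ and $\chi_0(y)J(y')$. The product $J\chi_0$ is bounded on $\mathbb R$. By induction, there is a constant $B$ such that

$$0\le\chi_n(y)\le\chi_0(y)\,\frac{(Be^{-\tau y})^n}{n!}. \tag{5.3}$$

It follows that $\chi_+=\sum_{n\ge0}(\tau^2\zeta)^n\chi_n$, and that $\chi_+>0$. It also follows that

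$$\hat\chi_n(z)=\int_{\mathbb R}e^{zy}\chi_n(y)\,dy$$

converges for $z>a+n\tau$.

**Lemma 5.1.** Let $\mathcal S_n$ be the part of $\mathcal S(u_+,u_-)$ coming from partitions with at most $n$ rows. Then

$$\hat\chi_n(\tau\sigma+n\tau)=\frac{\Gamma(u_+)\,\Gamma(u_-)}{\tau^{2n}\,(1+s_+)_n\,(1+s_-)_n}\;\mathcal S_n,$$

where $(x)_n=x(x+1)\cdots(x+n-1)$.

*Proof.* The Mellin transform of $K_{2a}$ gives $\hat\chi_0(z)=\Gamma(z+a)\Gamma(z-a)$.

For $z>a+n\tau$, both $e^{zy}\chi_n$ and $e^{zy}\chi_n''$ decay exponentially at $\pm\infty$, by (5.2) and (5.3). Hence so does $e^{zy}\chi_n'$. Integrating (5.2) by parts gives

$$(z^2-a^2)\,\hat\chi_n(z)=\hat\chi_n(z+1)+\hat\chi_{n-1}(z-\tau).$$

Set $r_n=\hat\chi_n/\hat\chi_0$ and $\omega(z)=\hat\chi_0(z-\tau)/\hat\chi_0(z+1)$. Dividing by $\hat\chi_0(z+1)=(z^2-a^2)\hat\chi_0(z)$, we find

$$r_n(z)=r_n(z+1)+\omega(z)\,r_{n-1}(z-\tau).$$

For $n\ge1$, (5.3) bounds $r_n(z)$ by a constant times $\hat\chi_0(z-n\tau)/\hat\chi_0(z)$. This tends to $0$ as $z\to+\infty$. Therefore

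$$r_n(z)=\sum_{m\ge0}\omega(z+m)\,r_{n-1}(z+m-\tau).$$

Write $z_i=\tau\sigma+i\tau$. Iterating down to $r_0=1$ yields

$$r_n(z_n)=\sum_{\lambda_1\ge\dots\ge\lambda_n\ge0}\ \prod_{i=1}^n\omega(z_i+\lambda_i).$$

Adding the box $(i,j)$ to $\lambda$ multiplies the summand by

$$\frac{\omega(z_i+j)}{\omega(z_i+j-1)}=\frac{(z_{i-1}+j-1)^2-a^2}{(z_i+j)^2-a^2}.$$

This is exactly the weight of that box in $k_\lambda(u_+)k_\lambda(u_-)$. Thus $r_n(z_n)=\mathcal S_n\prod_{i=1}^n\omega(z_i)$. Finally,

$$\omega(z_i)=\frac{\hat\chi_0(z_{i-1})}{\tau^2(s_++i)(s_-+i)\,\hat\chi_0(z_i)}.$$

The product telescopes, and $\hat\chi_0(z_0)=\Gamma(u_+)\Gamma(u_-)$. ∎

### 5.3 Mellin transform of the Wronskian

**Theorem 5.2.** For $b>0$, $a>0$ and $\sigma>a/\tau$, we have $W>0$ and

$$\int_0^\infty bW\,\zeta^{\sigma}\,\frac{d\zeta}\zeta=\Gamma(s_+)\Gamma(s_-)\,\Gamma(1+u_+)\Gamma(1+u_-)\;\mathcal S(u_+,u_-), \tag{5.4}$$

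as an equality in $(0,\infty]$.

*Proof.* Let $I=I_{2a/\tau}(2\sqrt w)$. As a function of $y$, it is a positive solution of (5.1) with the term $e^y$ removed.

*Step 1: $W$ is a monotone limit.* We have $[I,\chi_+]'=e^yI\chi_+>0$, and $[I,\chi_+]\to0$ as $y\to+\infty$. Hence $[I,\chi_+]<0$, and $\chi_+/I$ is a decreasing function of $y$.

Near $y=-\infty$, the Liouville–Green theorem provides a solution $\tilde\chi\sim I$ of (5.1), and $[\tilde\chi,\chi_-]=[I,2K_{2a/\tau}(2\sqrt w)]=\tau$. Decomposing $\chi_+$ on the basis $\tilde\chi,\chi_-$, we obtain

$$\frac{\chi_+}{I}\ \nearrow\ \frac{bW}{\tau}\qquad\text{as } w\to\infty \text{ with }\zeta\text{ fixed}. \tag{5.5}$$

*Step 2: integration at fixed $w$.* Now fix $w$ and let $\zeta=we^{\tau y}$ vary, so that $d\zeta/\zeta=\tau\,dy$. By positivity we may integrate the series for $\chi_+$ term by term. Lemma 5.1 gives

$$\int_0^\infty\chi_+\,\zeta^\sigma\frac{d\zeta}\zeta=\tau\,\Gamma(u_+)\Gamma(u_-)\Gamma(1+s_+)\Gamma(1+s_-)\sum_{n\ge0}\frac{\mathcal S_n\,w^{\sigma+n}}{\Gamma(1+s_++n)\,\Gamma(1+s_-+n)}. \tag{5.6}$$

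*Step 3: the limit $w\to\infty$.* Since $s_++s_-=2\sigma$, the denominator in (5.6) is equivalent to $\Gamma(1+\sigma+n)^2$ for large $n$. Stirling's formula and Laplace's method around $n=\sqrt w$ give

$$\sum_{n\ge0}\frac{w^{\sigma+n}}{\Gamma(1+s_++n)\,\Gamma(1+s_-+n)}\sim\frac{e^{2\sqrt w}}{2\sqrt\pi\,w^{1/4}}\sim I.$$

Any fixed number of terms is negligible in this sum, and $\mathcal S_n$ increases to $\mathcal S(u_+,u_-)$. So the series in (5.6), divided by $I$, tends to $\mathcal S(u_+,u_-)$.

The function $I$ depends only on $w$. By (5.5) and monotone convergence, the left-hand side of (5.6), divided by $I$, tends to $\tau^{-1}\int_0^\infty bW\zeta^{\sigma-1}d\zeta$. We conclude with

$$\tau\,\Gamma(u_\pm)\Gamma(1+s_\pm)=\Gamma(1+u_\pm)\Gamma(s_\pm).\qquad∎$$

### 5.4 Proof of the conjecture

**Theorem 5.3.** For all $0<b<1$, $\mu>0$ and $P\in\mathbb C$,

$$\boxed{\ Z(\mu,P)=W(\kappa,P),\qquad (b\kappa)^{1+b^2}=\frac{b^2\mu}{\Gamma(1-b^2)}\ }$$

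*Proof.* First let $a=ibP$ be positive. In the variables $\mu_\pm=\hat\mu e^{\pm bc}$ we have

$$\zeta^\sigma e^{2iPc}=\mu_+^{s_+}\mu_-^{s_-},\qquad b\,dc\,\frac{d\zeta}\zeta=\frac{d\mu_+}{\mu_+}\frac{d\mu_-}{\mu_-}.$$

By Tonelli's theorem,

$$\int_0^\infty bZ\,\zeta^\sigma\,\frac{d\zeta}\zeta=\Gamma(s_+)\Gamma(s_-)\;\mathbb E\big[L_+^{-s_+}L_-^{-s_-}\big]. \tag{5.7}$$

This is finite, and by Theorem 4.2 it equals the right-hand side of (5.4).

Thus $Z$ and $W$ are continuous positive functions of $\zeta$ with the same finite Mellin transform for all $\sigma>a/\tau$. They are therefore equal. Both are entire in $P$, so the equality extends to all $P$. ∎

## 6 Applications

### 6.1 Lee–Yang zeros

The ratio $Z(\mu,P)/Z(\mu,0)$ is the characteristic function of $2c$ under the sinh-Gordon probability measure.

**Corollary 6.1.** Let $0<E_1<E_2<\cdots$ be the eigenvalues of $-\partial_x^2+\kappa^2(e^{x/b}+e^{-bx})$ on $L^2(\mathbb R)$. Then

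$$\frac{Z(\mu,P)}{Z(\mu,0)}=\prod_{j\ge1}\Big(1-\frac{P^2}{E_j}\Big).$$

In particular, all zeros of $Z$ in $P$ are real and simple.

*Proof.* The Wronskian vanishes exactly when $P^2$ is an eigenvalue. At such a point $\psi_\pm$ are real and proportional, so $\partial W/\partial(P^2)=-\int\psi_+\psi_-\,dx\ne0$.

Put $\nu=2|P|/b$. Keeping only the larger exponential in (1.2) on each half-line gives

$$|Z|\le\frac2b\,\hat\mu^{-\nu}\,\Gamma(\nu)\,\Gamma(1+\tau\nu).$$

So $Z$ has order at most $1/2$ as a function of $P^2$, and Hadamard's factorization theorem applies. ∎

### 6.2 The free energy

**Corollary 6.2.** For fixed $P$ and $\mu\to\infty$,

$$Z(\mu,P)=2\pi\,e^{-\mathsf f\kappa}\big(1+O(1/\kappa)\big),\qquad \mathsf f=\frac{2Q}{\sqrt\pi}\,\Gamma\Big(1-\frac b{2Q}\Big)\Gamma\Big(1-\frac1{2bQ}\Big).$$

Since $\kappa$ is an explicit multiple of $\mu^{1/(1+b^2)}$, this gives the free energy with its exact constant.

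*Proof.* Let $U=e^{x/b}+e^{-bx}$. Apply the Liouville–Green theorem on all of $\mathbb R$, with $V=\kappa^2U$ and $q=-P^2$. Then $\mathcal V=O(1/\kappa)$. Matching the normalizations of Definition 2.1 and evaluating the Wronskian at $x=0$ gives the stated form, with

$$\mathsf f=\int_{\mathbb R}\big(e^{x/2b}+e^{-bx/2}-\sqrt U\big)\,dx.$$

For $r>0$, Euler's beta integral gives

$$\frac{\Gamma(rb/Q)\,\Gamma(r/bQ)}{Q\,\Gamma(r)}=\int_{\mathbb R}U^{-r}dx=\int_0^\infty(U^{-r}-e^{-rx/b})\,dx+\int_{-\infty}^0(U^{-r}-e^{rbx})\,dx+\frac Qr.$$

The first and last expressions are meromorphic for $\operatorname{Re}r>-1$. At $r=-1/2$ the last one equals $-\mathsf f$, which gives the formula. ∎

### 6.3 Small deviations

For a single mass, (1.1) says that $\mathbb P(L_+\le\varepsilon)=\exp(-\varepsilon^{-1/b^2})$. For the two masses together we obtain the following.

**Corollary 6.3.** We have

$$\lim_{\varepsilon\to0}\ \varepsilon^{1/b^2}\ln\mathbb P\big(\sqrt{L_+L_-}\le\varepsilon\big)=-2\Big(\frac{\mathsf f}{2Q}\Big)^{1+1/b^2}.$$

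*Proof.* Let $\mathcal L(r)=\mathbb E\big[e^{-r\sqrt{L_+L_-}}\big]$ and $\mathcal G(r)=\int_{\mathbb R}\mathcal L(r\cosh c)\,dc$. Shifting and rescaling $c$ in (1.2) gives $bZ(\mu,0)=\mathcal G(2\hat\mu)$. By Corollary 6.2,

$$-\ln\mathcal G(r)\sim Ar^\alpha,\qquad \alpha=\frac1{1+\tau},\qquad A=\frac{\mathsf f}b\Big(\frac\tau2\Big)^\alpha.$$

Since $\mathcal G(r)\ge2\delta\,\mathcal L(r\cosh\delta)$ for every $\delta>0$, we get $\mathcal L(r)\le e^{-(A-o(1))r^\alpha}$. This bound shows that the region $|c|>1$ contributes $o(\mathcal G(r))$ to $\mathcal G(r)$. The remaining region contributes at most $2\mathcal L(r)$. Hence $-\ln\mathcal L(r)\sim Ar^\alpha$.

De Bruijn's Tauberian theorem [25, Thm. 4.12.9] turns this into

$$-\ln\mathbb P\big(\sqrt{L_+L_-}\le\varepsilon\big)\sim(1-\alpha)\,A^{1/(1-\alpha)}\,(\alpha/\varepsilon)^{\alpha/(1-\alpha)},$$

which is the claim. ∎

### 6.4 Duality and the functional equation

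The reflection $x\to-x$ shows that $W(\kappa,P)$ is invariant under $b\to1/b$. This is the duality $\beta\to1/\beta$ of $\beta$-ensembles. The next relation was found for $W$ in [13], and we recall its derivation. By Theorem 5.3 it now holds for the path integral.

**Corollary 6.4.** As a function of $\vartheta=\ln\kappa$, $Z$ extends to an entire function, and

$$Z(\vartheta)\,Z(\vartheta+i\pi)-Z\Big(\vartheta+\frac{i\pi b}Q\Big)\,Z\Big(\vartheta+\frac{i\pi}{bQ}\Big)=4\pi^2.$$

*Proof.* The Volterra iteration for $\chi_+$, with $V=e^y$, converges on horizontal half-lines in $|\operatorname{Im}y|\le\pi$, locally uniformly in $\zeta\in\mathbb C$. So $\chi_+$ is entire in $(y,\zeta)$, and its asymptotic form holds in that strip. The same applies to $\psi_-$ by duality.

Consider the two symmetries of (1.3)

$$\Omega_+:(x,\vartheta)\mapsto\Big(x+\frac{2\pi i}Q,\ \vartheta+\frac{i\pi b}Q\Big),\qquad \Omega_-:(x,\vartheta)\mapsto\Big(x-\frac{2\pi i}Q,\ \vartheta+\frac{i\pi}{bQ}\Big).$$

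The map $\Omega_-$ fixes $y$ and $\zeta$, so $\Omega_-\psi_+=\psi_+$. By duality, $\Omega_+\psi_-=\psi_-$.

The map $\Omega_+$ sends $y$ to $y+2\pi i$. The asymptotics on the line $\operatorname{Im}y=-\pi$ give $[\psi_+,\Omega_+\psi_+]=-2\pi i$. By duality, $[\psi_-,\Omega_-\psi_-]=2\pi i$.

The result is now the Plücker relation

$$[\psi_+,\psi_-]\,[\Omega_+\psi_+,\Omega_-\psi_-]-[\psi_+,\Omega_-\psi_-]\,[\Omega_+\psi_+,\psi_-]=[\psi_+,\Omega_+\psi_+]\,[\psi_-,\Omega_-\psi_-].\qquad∎$$

### 6.5 The critical point

As $b\to1$, the variables $L_\pm$ converge in probability to the total masses of the critical chaos measures of $\pm X$, suitably normalized [26] (see also [2]). We keep the notation $L_\pm$ for the limits.

**Corollary 6.5.** At $b=1$, the integral

$$\int_{\mathbb R}dc\;e^{2iPc}\;\mathbb E\Big[\exp\big(-\kappa^2(e^cL_++e^{-c}L_-)\big)\Big]$$

equals the Wronskian $W(\kappa,P)$ of the modified Mathieu equation

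$$-\psi''+2\kappa^2\cosh x\;\psi=P^2\psi.$$

*Proof.* Let $b\to1$ in Theorem 5.3 at fixed $\kappa$, so that $\hat\mu\to\kappa^2$. The moments $\mathbb E[L_\pm^{-s}]=\Gamma(1+b^2s)$ stay bounded for each $s>0$. Dominated convergence therefore applies to (1.2). On the other side, $W$ is continuous in $b$. ∎

## 7 Conclusion

We have proved the ODE/IM formula for the partition function of the boundary sinh-Gordon model, starting from its probabilistic definition, for all $0<b\le1$. Each of the two exponentials separately obeys the loop equations of a circular ensemble. The Gaussian scalar product couples the two ensembles through a Cauchy kernel, and the resulting sum over partitions is resummed by a Schrödinger equation.

Two questions are left open. The first is the one-point function of a general boundary exponential, for which a formula is conjectured in [27]. Such an insertion breaks rotation invariance, so the orthogonality used in Lemma 4.1 is lost. The second is the model with a bulk interaction, to which the present argument does not apply.

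## Appendix A: Proof of Theorem 3.2

Gaussian integration by parts plays here the role of the change of variables in a matrix integral, as it does for the Ward identities of Liouville theory [28].

Put $N=-s$ and $m_k=\int e^{ik\theta}e^{h}\,M_+(d\theta)$. Since $|m_k|\le m_0$ and negative moments are finite, we may differentiate $\Phi_s=\mathbb E[m_0^N]$ under the expectation any number of times. In particular,

$$\partial_k\Phi_s=N\,\mathbb E[m_0^{N-1}m_k],\qquad \partial_k\partial_l\Phi_s=N(N-1)\,\mathbb E[m_0^{N-2}m_km_l]+\partial_{k+l}\Phi_s. \tag{A.1}$$

The first formula also holds for $k=0$, with the convention $\partial_0=N$. Rotation invariance of $\Phi_s$ follows from that of $X$.

**The regularized equation.** Let $\nu_\varepsilon=\exp\big(h+bX_\varepsilon-\frac{b^2}2C_\varepsilon(0)\big)\frac{d\theta}{2\pi}$, with total mass $|\nu_\varepsilon|$. Let $v(\theta)=e^{ik\theta}$. The integral of a derivative over the circle vanishes, so

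$$\int\big(v'+vh'+b\,vX_\varepsilon'\big)\,d\nu_\varepsilon=0.$$

Multiply by $N|\nu_\varepsilon|^{N-1}$ and take the expectation. We remove $X'_\varepsilon(\theta)$ by Gaussian integration by parts. Its covariance with $X_\varepsilon(\theta')$ is $C_\varepsilon'(\theta-\theta')$, which is odd and vanishes at $\theta'=\theta$. Only the factor $|\nu_\varepsilon|^{N-1}$ therefore contributes. After symmetrization we get

$$N\,\mathbb E\Big[|\nu_\varepsilon|^{N-1}\!\int(v'+vh')\,d\nu_\varepsilon\Big]+b^2N(N-1)\,\mathbb E\Big[|\nu_\varepsilon|^{N-2}\!\iint\mathcal K_\varepsilon\,d\nu_\varepsilon\,d\nu_\varepsilon\Big]=0, \tag{A.2}$$

where $\mathcal K_\varepsilon(\theta,\theta')=\frac12\big(v(\theta)-v(\theta')\big)\,C_\varepsilon'(\theta-\theta')$.

**The limit $\varepsilon\to0$.** The function $C_\varepsilon'$ is the convolution of the principal value of $-\cot(\theta/2)$ with a smooth bump at scale $\varepsilon$. Hence

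$$|C_\varepsilon'(\theta)|\le \frac{\mathrm{const}}{\max(|\theta|,\varepsilon)}\qquad\text{on }[-\pi,\pi].$$

So the kernels $\mathcal K_\varepsilon$ are uniformly bounded. Away from the diagonal they converge locally uniformly to

$$\mathcal K=-\frac{v(\theta)-v(\theta')}2\cot\frac{\theta-\theta'}2=-\frac i2\big(z^k+z'^k\big)-i\sum_{l=1}^{k-1}z^lz'^{\,k-l},$$

where $z=e^{i\theta}$ and $z'=e^{i\theta'}$.

The limit of $\nu_\varepsilon$ has no atoms, so its square gives no mass to the diagonal. The quantities inside both expectations in (A.2) therefore converge in probability. They are bounded by a constant times $|\nu_\varepsilon|^{N}$, which is uniformly integrable by fact 2 of Section 2.1.

Passing to the limit and dividing by $i$, we obtain, with $\beta=-b^2$,

$$N\,\mathbb E\Big[m_0^{N-1}\Big(km_k+\sum_jjt_jm_{j+k}\Big)\Big]+\beta N(N-1)\,\mathbb E\Big[m_0^{N-1}m_k+m_0^{N-2}\sum_{l=1}^{k-1}m_lm_{k-l}\Big]=0.$$

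Now insert (A.1). The coefficient of $\partial_k\Phi_s$ is

$$k+\beta(N-1)-\beta(k-1)=\beta N+(1-\beta)k,$$

and the other terms are those of (3.1). ∎

## Appendix B: End of the proof of Theorem 4.2

**Convergence of the series.** Let $u$ range over a compact set avoiding the poles $-i\tau-j$, $i,j\ge1$. Let $u_0=1+\max|u|$. For a box $(i,j)$ put $d=(i-1)\tau+j-1$. When $d$ is large,

$$\ln\Big|\frac{u+d}{u+d+1+\tau}\Big|=-\int_0^{1+\tau}\operatorname{Re}\frac{1}{u+d+r}\,dr\le-\int_0^{1+\tau}\frac{dr}{u_0+d+r}.$$

Indeed, $\operatorname{Re}(1/z)\ge1/(\operatorname{Re}z+1)$ as soon as $\operatorname{Re}z>(\operatorname{Im}z)^2$.

Only finitely many boxes escape this bound. Hence $|k_\lambda(u)|\le\mathrm{const}\cdot k_\lambda(u_0)$, uniformly in $\lambda$ and $u$. We know from Section 4.2 that $\mathcal S(u_0,u_0)<\infty$. So $\mathcal S$ converges absolutely and locally uniformly away from its poles. In particular, the right-hand side of (4.3) is holomorphic for $\operatorname{Re}s_\pm>-1/\tau$.

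**Convergence of the expectation.** Take real $s_\pm>-1/\tau$, and consider

$$r\longmapsto\mathbb E\big[L_+^{-s_+}L_-^{-s_-}\,e^{-r\ln(L_+L_-)}\big].$$

This is the two-sided Laplace transform of a positive measure. For large real $r$ it is finite, and equals the right-hand side of (4.3) at $(s_++r,\,s_-+r)$. The latter is holomorphic in a half-plane $\operatorname{Re}r>-\delta$, with $\delta>0$.

By Landau's theorem [29, Ch. II, §5], a finite abscissa of convergence of the Laplace transform of a positive measure is a singular point. The transform therefore converges at $r=0$, and (4.3) holds for all real $s_\pm>-1/\tau$. Both sides are then holomorphic for $\operatorname{Re}s_\pm>-1/\tau$, so they agree there. ∎
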